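\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
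\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\renewcommand{\subset}{\subseteq}

\subjclass{22E50, 20C20, 18G80}
\title{Stratification of smooth representations in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a connected reductive group $G$ over a nonarchimedean local field of residue characteristic $p$, and a regular Noetherian $\ZZ[1/p]$-algebra $A$ of finite dimension. We classify complexes of smooth $A[G]$-modules up to direct sums, cones and tensor products: the localizing tensor ideals correspond to the subsets of the homogeneous spectrum of the cohomology ring $\rH^*(G,A)$. Over a field of characteristic $\ell\neq p$ we prove a Jordan decomposition, which identifies each minimal ideal with a minimal ideal for a finite extension of the centralizer of an elementary abelian $\ell$-subgroup. Finally, when $\ell$ is not a torsion prime, we parametrize the spectrum by Galois-invariant semisimple coadjoint classes of the dual group, enhanced by characters of a component group. There is no restriction on $p$, on the ramification of $G$, or on the depth.
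\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a nonarchimedean local field whose residue field has $q$ elements and characteristic $p$, and $G=\bG(F)$ for a connected reductive $F$-group $\bG$. Our coefficient ring $A$ is a regular Noetherian $\ZZ[1/p]$-algebra of finite Krull dimension, for instance $\ZZ[1/p]$, $\ZZ_\ell$ or $\overline{\mathbb F}_\ell$. The usual way to organize the category $\Rep_A(G)$ of smooth $A[G]$-modules is to spread it over the spectrum of its center. The finiteness theorems of \cite{DHKM1} make this possible, and the intertwining operators and $j$-function of Moss and Trias \cite{MT} describe how induced representations vary over that spectrum.

At a non-banal prime $\ell$ the category has infinite global dimension, and there is a second set of directions, which the center does not see. The categorical local Langlands conjecture predicts what they are. In the form given by Fargues and Scholze \cite{FS}, finitely generated representations of finite projective dimension should give coherent complexes with nilpotent singular support on the stack of Langlands parameters. In the form given by Zhu \cite{Zhu}, all finitely generated representations should give coherent complexes. Singular supports are sets of pairs $(\phi,\xi)$, with $\phi$ a parameter and $\xi\in\widehat{\mathfrak g}^*(1)$ a vector fixed by the Weil group. One therefore expects the representation theory of $G$ to be stratified by the semisimple part of $\xi$, with each stratum governed by a group dual to the centralizer of $\xi$. Our aim is to establish a stratification of this shape unconditionally, and to show that it is the finest one compatible with tensor products.

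Let $\cT(G)$ be the coderived category of $\Rep_A(G)$, recalled in \ref{subsec:categories}. It is a tensor triangulated category containing $D^b(\Rep_A(G))$, and its compact objects are the bounded complexes of finitely generated modules. A \emph{localizing ideal} is a triangulated subcategory closed under direct sums and under tensoring with arbitrary objects. Let $V_G$ be the set of homogeneous prime ideals of
$$\rH^*(G,A)=\Ext^*_{\Rep_A(G)}(A,A).$$
We attach to each object $X$ a subset $\supp X\subset V_G$.

\begin{thm}\label{introthm:strat}
The $A$-algebra $\rH^*(G,A)$ is finitely generated. The map
$$Z\longmapsto \cT(G)_Z=\{X:\supp X\subset Z\}$$
is a bijection from the subsets of $V_G$ to the localizing ideals of $\cT(G)$. Moreover $\supp(X\otimes Y)=\supp X\cap\supp Y$.
\end{thm}

Thus the support is the only obstruction to building one representation from another. For admissible representations the construction takes finitely many steps. Let $\cD\subset D^b(\Rep_A(G))$ consist of the complexes whose cohomology is finitely generated and admissible over $A$. For $X\in\cD$, let $\cG(X)$ be the set of complexes
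$$\ind_K^G(L\otimes_A X^{K'}),$$
where $K$ is a compact open subgroup, $K'\subset K$ is an open normal pro-$p$ subgroup, and $L$ is an $A[K/K']$-module which is finitely generated and projective over $A$.

\begin{thm}\label{introthm:adm}
The supports of the objects of $\cD$ are exactly the closed subsets of $V_G$. For $X,Y\in\cD$, we have $\supp Y\subset\supp X$ if and only if $Y$ is obtained from $\cG(X)$ by finitely many shifts, cones and direct summands.
\end{thm}

The support is constant along the families of unramified twists on which the $j$-function lives, and the support of a parabolic induction does not depend on the parabolic (Proposition~\ref{prop:parabolic}). So $i_P^G(\sigma)$ and $i_Q^G(\sigma)$ can always be built from one another, including at the points where the intertwining operator $J_{Q|P}$ has a pole or fails to be invertible.

Next we identify the minimal ideals $\cT(G)_{\fp}:=\cT(G)_{\{\fp\}}$ when $A=k$ is a field of characteristic $\ell\neq p$. Each $\fp\in V_G$ is the image of a point $\fq\in V_E$, where $E\subset G$ is an elementary abelian $\ell$-subgroup and $\fq$ comes from no proper subgroup of $E$. The pair $(E,\fq)$ is unique up to conjugacy. Its stabilizer $D\subset G$ contains the centralizer of $E$ with finite index. Let $\fp'$ be the image of $\fq$ in $V_D$.

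\begin{thm}[Jordan decomposition]\label{introthm:jordan}
Restriction to $D$, followed by inverting a cohomology class, is an equivalence of triangulated categories
$$\cT(G)_{\fp}\overset{\sim}{\longrightarrow}\cT(D)_{\fp'}$$
which is compatible with tensor products.
\end{thm}

In general $D$ has smaller dimension than $G$. For example, if $G=GL_n(F)$, the order of $q$ modulo $\ell$ is $n\geq2$, and $E\neq1$, then $D$ is the normalizer of an unramified elliptic torus. The equivalence treats all depths at once and uses no theory of types.

\subsection{Relation to other work}
For finite groups over a field, Theorem~\ref{introthm:adm} goes back to Benson, Carlson and Rickard \cite{BCR}, and Theorem~\ref{introthm:strat} is the stratification theorem of Benson, Iyengar and Krause \cite{BIK2}. The latter was extended to rings of coefficients in \cite{Bar,BIKP,BBIKP}, and it is our main input. Passing from finite groups to infinite ones through an action on a contractible complex is a classical idea; see \cite{Qui,Bro} for cohomology rings and \cite{MS} for stable categories of discrete groups. Our description of $V_G$ follows Quillen. Since $G$ need not have any useful finite-dimensional representation, we take Chern classes of a compatible system of regular representations, a device familiar from \cite{LO}. For finite groups, statements like Theorem~\ref{introthm:jordan} are forms of the Green correspondence; compare \cite{Ben}.

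Treumann and Venkatesh \cite{TV} proposed that Tate cohomology with respect to an automorphism of order $\ell$ realizes Langlands functoriality modulo $\ell$. This was established for Fargues--Scholze parameters by Feng \cite{Fen}, and was used by Cotner and Feng \cite{CF} to compute those parameters. Theorem~\ref{introthm:jordan} shows that a functor of this kind is an equivalence on the appropriate stratum. Its key step, Lemma~\ref{lem:brauer}, is the computation with the Brauer homomorphism that underlies the Glauberman correspondence.

\subsection{An application: Langlands duality for the spectrum}
Let $k=\overline{\mathbb F}_\ell$ with $\ell\neq p$, and let $\Gamma=\Gal(F^s/F)$. Let $\bT$ and $W$ be the abstract Cartan and the absolute Weyl group of $\bG$. Put
$$\ft=\bT(F^s)[\ell]\otimes k=X_*(\bT)\otimes k(1),\qquad \fc=\ft/W .$$
Then $\ft=\widehat{\ft}^{\,*}(1)$, where $\widehat\ft$ is the Lie algebra of the dual torus over $k$. So $\fc^\Gamma$ is the natural target for the semisimple part of a singular vector. A point $\xi\in\fc^\Gamma$ determines a quasisplit group $\bG_\xi$, whose roots are the roots of $\bG$ vanishing on $\xi$ (Section~\ref{sec:dual}). Write $\widehat G_\xi$ for its complex dual group, and $V_G(k)$ for the set of $k$-points of the even part of $\rH^*(G,k)$.

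\begin{thm}\label{introthm:dual}
Suppose $\ell$ is not a torsion prime for $\bG$. There is a canonical map $V_G(k)\to\fc^\Gamma$, which is surjective if $\bG$ is quasisplit. The choice of a point in the fiber over $\xi$ identifies that fiber with the character group of
$$\pi_0\big(Z(\widehat G_\xi)^\Gamma/Z(\widehat G)^\Gamma\big).$$
The elementary abelian subgroup attached to a point of the fiber has as its centralizer an inner form of $\bG_\xi$.
\end{thm}

The hypothesis is empty for $GL_n$ and $Sp_{2n}$. In general it holds if $\ell>5$ and $\ell$ does not divide the order of $\pi_1(\bG_{\mathrm{der}})$.

These results fall short of the conjectures that motivate them. We prove neither the categorical conjecture nor local Langlands in families \cite{DHKM2}, and we make no assertion relating the support of a representation to its Fargues--Scholze parameter.

\section{Notation and preliminaries}\label{sec:notation}

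\subsection{Categories}\label{subsec:categories}
Let $H$ be a closed subgroup of $G$ or a finite group. Let $\Lat_A(H)$ be the exact category of smooth $A[H]$-modules that are projective over $A$, of any rank. We define $\cT(H)$ to be its coderived category. This is the quotient of the homotopy category of $\Lat_A(H)$ by the smallest triangulated subcategory that is closed under direct sums and contains the total complexes of all short exact sequences of complexes. Bounded exact complexes vanish in $\cT(H)$. We write $\langle X\rangle$ for the localizing ideal generated by $X$.

An exact functor preserving direct sums descends to coderived categories, and so does an adjunction between two such functors. In this way we obtain the tensor product $\otimes=\otimes_A$, pullback along continuous homomorphisms, and compact induction $\ind_K^H$ from an open subgroup $K$, which is left adjoint to restriction. If $K'$ is an open normal pro-$p$ subgroup of a compact group $K$, we also obtain $X\mapsto X^{K'}$, which is right adjoint to inflation. We omit inflation from the notation. The Mackey formula and the projection formula
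\begin{equation}\label{eq:projection}
\ind_K^H(Y\otimes\res_KX)\cong\ind_K^H(Y)\otimes X
\end{equation}
hold already for complexes.

Every smooth module has a resolution of length at most $\dim A$ by objects of $\Lat_A(H)$. Hence $\cT(H)$ is also the coderived category of $\Rep_A(H)$ \cite[Appendix A.5]{Pos2}. In particular, a class $\zeta\in\rH^n(H,A)$ gives a morphism $A\to A[n]$ in $\cT(H)$. We write $A[\zeta^{-1}]$ for the homotopy colimit of its iterates.

The category $\Rep_A(G)$ is locally Noetherian by \cite{Dat,DHKM1}. By \cite[\S3.7]{Pos1} and \cite[Prop.~2.3]{Kra}, it follows that $\cT(G)$ is the homotopy category of injectives, that it contains $D^b(\Rep_A(G))$ as a full subcategory, and that it is compactly generated, with compact objects the bounded complexes with finitely generated cohomology. The same holds for finite groups. We use Neeman's lemma \cite{Nee}: a compact object in the localizing subcategory generated by a set of compact objects lies in the thick subcategory they generate.

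We identify the homogeneous spectrum $V_H$ of $\rH^*(H,A)$ with that of the commutative ring $\rH^{\ev}(H,A)$.

\subsection{Finite groups}
If $H$ is finite, $\Lat_A(H)$ is a Frobenius category whose injective objects are the projective $A[H]$-modules. So $\cT(H)$ is the homotopy category of projective $A[H]$-modules, which is stratified by $\rH^*(H,A)$ by \cite{BIK2,BIKP,BBIKP}. We use this in the following form.

\begin{thm}\label{thm:finite}
For $H$ finite, each $X\in\cT(H)$ has a support $\supp_HX\subset V_H$, which is closed if $X$ is compact. It has the following properties.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item The support is invariant under shifts, and takes direct sums to unions and tensor products to intersections. The support of a cone lies in the union of the supports of the source and the target.
\item We have $Y\in\langle X\rangle$ if and only if $\supp_HY\subset\supp_HX$. Every singleton is a support.
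\item For a homomorphism $f:H'\to H$, the support of $f^*X$ is the preimage of $\supp_HX$ in $V_{H'}$.
\item If no prime in $\supp_HY$ contains a prime in $\supp_HX$, then $\Hom(X,Y)=0$.
\item For a homogeneous class $\zeta$, the cones of $\zeta$ and of $A\to A[\zeta^{-1}]$ have support $V(\zeta)$. The support of $A[\zeta^{-1}]$ is the complement of $V(\zeta)$.
\end{enumerate}
\end{thm}

Here (S2) and the tensor product formula are the stratification theorem. The other properties, apart from (S3), are general facts from \cite{BIK1}. By (S2), it suffices to check (S3) on the local cohomology object of a prime. That object is a localized stable Koszul complex, for which (S3) is immediate.

\subsection{Compact groups}
Let $K\subset G$ be a compact subgroup. Choose a basis of neighborhoods $K_0\supseteq K_1\supseteq\cdots$ of the identity consisting of open normal pro-$p$ subgroups. Since $p$ is invertible in $A$, we have $\rH^*(K,A)=\rH^*(K/K_n,A)$ for all $n$. Every complex decomposes functorially as
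\begin{equation}\label{eq:levels}
X=\bigoplus_{n\geq0}X_n,\qquad X^{K_n}=X_0\oplus\dots\oplus X_n .
\end{equation}
Put $\supp_KX=\bigcup_n\supp_{K/K_n}X^{K_n}\subset V_K$. By (S3), inflation between the finite quotients $K/K_n$ does not change supports. So this set is independent of the basis, and it equals $\bigcup_n\supp_{K/K_n}X_n$.

\begin{lemma}\label{lem:compact}
Properties \textup{(S1)--(S5)} hold for compact subgroups of $G$ and continuous homomorphisms between them. If $J\subset K$ is open, the support of $\ind_J^KY$ is the image of $\supp_JY$.
\end{lemma}

\begin{proof}
Properties (S1), (S3) and (S5) follow from \eqref{eq:levels}. Property (S4) follows from $\Hom(X,Y)=\prod_n\Hom(X_n,Y^{K_n})$.

For $\fp\in V_K$, choose $\kappa_\fp\in\cT(K/K_0)$ with support $\{\fp\}$. By Theorem~\ref{thm:finite}, $X_n$ generates the same localizing ideal of $\cT(K/K_n)$ as the $\kappa_\fp$ with $\fp\in\supp X_n$. After inflation, $\langle X\rangle$ is generated by the $\kappa_\fp$ with $\fp\in\supp_KX$. This gives (S2).

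Finally, $\kappa_\fp\otimes\ind_J^KY=\ind_J^K(\res_J\kappa_\fp\otimes Y)$, and induction kills no nonzero object, by the Mackey formula. So this object is nonzero exactly when $\supp_JY$ meets the fiber over $\fp$.
\end{proof}

\subsection{The building}
The extended building $\cB$ of $G$ is the product of the reduced building with a real vector space, on which $G$ acts through a lattice of translations. Cut the second factor into cubes using a basis of that lattice, and take the barycentric subdivision of the product. Then $G$ acts simplicially, with compact open stabilizers and finitely many orbits of simplices. It preserves an ordering of the vertices of each simplex. By the Bruhat--Tits fixed point theorem, a compact subgroup stabilizing a nonempty convex subcomplex fixes one of its vertices.

\begin{definition}
A closed subgroup $H\subset G$ is \emph{of finite type} if it stabilizes a nonempty convex subcomplex $\cB_H\subset\cB$ and has finitely many orbits on its simplices.
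\end{definition}

The group $G$ and its compact subgroups are of finite type. For $H$ of finite type, let $\Sigma_i$ be a set of representatives for the orbits of $i$-simplices of $\cB_H$. The chain complex of $\cB_H$ is a finite resolution
\begin{equation}\label{eq:chains}
0\to C_d\to\dots\to C_0\to A\to0,\qquad C_i=\bigoplus_{\sigma\in\Sigma_i}\ind_{H_\sigma}^HA .
\end{equation}
Tensoring with $X$ and using \eqref{eq:projection} gives:

\begin{lemma}\label{lem:building}
Every $X\in\cT(H)$ lies in the triangulated subcategory generated by the finitely many objects $\ind_{H_\sigma}^H\res_{H_\sigma}X$.
\end{lemma}

\section{Supports and tensor ideals}\label{sec:support}

In this section $H\subset G$ is a subgroup of finite type. For a closed subgroup $K\subset H$, we write $r_K:V_K\to V_H$ for the map induced by restriction.

\subsection{The spectrum}
Consider pairs $(K,\fq)$, with $K\subset H$ compact and $\fq\in\Spec\rH^{\ev}(K,A)$. Let $\sim$ be the smallest equivalence relation such that $(K,\fq)\sim(K',\fq')$ whenever conjugation by an element of $H$ maps $K$ into $K'$ and the induced map on spectra sends $\fq$ to $\fq'$.

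\begin{thm}\label{thm:spectrum}
\begin{enumerate}[(i)]
\item The $A$-algebra $\rH^*(H,A)$ is finitely generated. For every subgroup $H'\subset H$ of finite type, $\rH^*(H',A)$ is a finite module over it.
\item Restriction induces a bijection from the equivalence classes of pairs $(K,\fq)$ to $\Spec\rH^{\ev}(H,A)$. In the class lying over a homogeneous prime, all the primes $\fq$ are homogeneous.
\end{enumerate}
\end{thm}

We postpone the proof to Section~\ref{sec:proof} and first draw the consequences.

\begin{definition}
For $X\in\cT(H)$, put $\supp X=\bigcup_Kr_K(\supp_K\res_KX)$, where $K$ runs over the compact subgroups of $H$.
\end{definition}

\begin{prop}\label{prop:support}
\begin{enumerate}[(i)]
\item For every compact $K\subset H$, we have $\supp_K\res_KX=r_K^{-1}(\supp X)$.
\item Properties \textup{(S1)} and \textup{(S5)} hold for $H$. Property \textup{(S3)} holds for the inclusion of a subgroup of finite type.
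\item For $K$ compact and open in $H$, we have $\supp\ind_K^HY=r_K(\supp_KY)$.
\end{enumerate}
\end{prop}

\begin{proof}
By (S3) for compact groups, the condition $\fq\in\supp_K\res_KX$ is preserved in both directions by each relation generating $\sim$. By Theorem~\ref{thm:spectrum}(ii), it depends only on $r_K(\fq)$. This proves (i). The maps $r_K$ are jointly surjective, so (ii) follows from (i) and Lemma~\ref{lem:compact}.

For (iii), let $J\subset H$ be compact. The Mackey formula writes $\res_J\ind_K^HY$ as a sum of objects induced from the restrictions of conjugates ${}^hY$ to $J\cap hKh^{-1}$. By Lemma~\ref{lem:compact}, their supports map into $r_K(\supp_KY)$. For the reverse inclusion, note that $Y$ is a summand of $\res_K\ind_K^HY$.
\end{proof}

\subsection{Localizing ideals}
The next result completes the proof of Theorem~\ref{introthm:strat}.

\begin{thm}\label{thm:strat}
For $X,Y\in\cT(H)$, we have $Y\in\langle X\rangle$ if and only if $\supp Y\subset\supp X$. The map $Z\mapsto\cT(H)_Z$ is a bijection from subsets of $V_H$ to localizing ideals.
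\end{thm}

\begin{proof}
Each $\cT(H)_Z$ is a localizing ideal by (S1), which gives one implication.

Suppose $\supp Y\subset\supp X$, and let $K$ be compact and open in $H$. By Proposition~\ref{prop:support}(i) and Lemma~\ref{lem:compact}, we have $\res_KY\in\langle\res_KX\rangle$. Consider the objects $U\in\cT(K)$ such that $\ind_K^H(U'\otimes U)\in\langle X\rangle$ for all $U'\in\cT(K)$. They form a localizing ideal, which contains $\res_KX$ by \eqref{eq:projection}. Hence $\ind_K^H\res_KY\in\langle X\rangle$. Lemma~\ref{lem:building} now gives $Y\in\langle X\rangle$.

Every compact subgroup of $H$ lies in a compact open one. So Theorem~\ref{thm:spectrum}(ii) and Proposition~\ref{prop:support}(iii) show that every singleton is a support, and $Z\mapsto\cT(H)_Z$ is injective.

Finally, let $\mathcal S$ be a localizing ideal, and let $Z$ be the union of the supports of its objects. Summing one object for each point of $Z$ gives $X\in\mathcal S$ with $\supp X=Z$. Then $\cT(H)_Z=\langle X\rangle\subset\mathcal S\subset\cT(H)_Z$.
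\end{proof}

The primes containing all classes of positive degree form a copy of $\Spec A$ in $V_G$.

\begin{corollary}
A finitely generated smooth $A[G]$-module has finite projective dimension if and only if its support lies in $\Spec A$.
\end{corollary}

\begin{proof}
The objects induced from open pro-$p$ subgroups generate a localizing subcategory, which is an ideal by \eqref{eq:projection}. By Proposition~\ref{prop:support}(iii) and Theorem~\ref{thm:strat}, it is $\cT(G)_{\Spec A}$. It is also the localizing subcategory generated by the finitely generated projective modules. Now apply Neeman's lemma.
\end{proof}

\subsection{Admissible representations}

\begin{proof}[Proof of Theorem~\ref{introthm:adm}]
Let $X\in\cD$. By admissibility, $L\otimes X^{K'}$ is compact in $\cT(K/K')$, so it has closed support. Thus the objects of $\cG(X)$ are compact. Their supports lie in $\supp X$ by Proposition~\ref{prop:support}, and are closed because $r_K$ comes from a finite ring homomorphism.

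Let $Y\in\cD$ with $\supp Y\subset\supp X$, and let $K$ be compact open. Then $\res_KY$ lies in the localizing ideal generated by the $X^{K'}$. The category $\cT(K)$ is generated by the modules $L$ that are finitely generated and projective over $A$. So this ideal is the localizing subcategory generated by the objects $L\otimes X^{K'}$. Here we may assume that $K'$ acts trivially on $L$, because shrinking $K'$ only adds summands to $X^{K'}$. By Lemma~\ref{lem:building}, $Y$ lies in the localizing subcategory generated by $\cG(X)$. By Neeman's lemma, it lies in the thick one. The converse implication follows from (S1).

Taking $Y=X$ shows that $\supp X$ is covered by finitely many closed subsets of $V_G$ contained in it. So it is closed. Conversely, the closed set $V(\zeta_1,\dots,\zeta_n)$ is the support of the tensor product of the cones of the $\zeta_i$, and this object lies in $\cD$.
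\end{proof}

\subsection{Unramified twisting and parabolic induction}
Let $P=MU$ be a parabolic subgroup of $G$. Let $M^0$ be the subgroup of $M$ generated by its compact subgroups, and let $\Psi_M$ be the $A[M]$-module $A[M/M^0]$, the universal unramified character used in \cite{MT}. The functor $i_P^G$ is exact and preserves direct sums. In the following statement it may be normalized or not.

\begin{prop}\label{prop:parabolic}
For $\sigma\in\cT(M)$, both $i_P^G(\sigma)$ and $i_P^G(\sigma\otimes\Psi_M)$ have support $r_M(\supp\sigma)$. They generate the same localizing ideal, and this ideal does not depend on $P$.
\end{prop}

\begin{proof}
On a compact subgroup of $M$, the modulus character is trivial and $\sigma\otimes\Psi_M$ is a sum of copies of $\sigma$. So it suffices to treat the unnormalized induction of $\sigma$.

Let $K\subset G$ be compact open, and let $K'\subset K$ be open, normal and pro-$p$. Put $J_g=K\cap gPg^{-1}$. Then
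$$(i_P^G\sigma)^{K'}=\bigoplus_{g\in K\backslash G/P}\ind_{J_gK'/K'}^{K/K'}({}^g\sigma)^{J_g\cap K'} .$$
It follows that $\supp i_P^G\sigma$ is the union of the sets $r_J(\supp_J\sigma)$ over the compact subgroups $J\subset P$.

The group $U$ is a union of pro-$p$ groups. Hence inflation $\rH^*(M,A)\to\rH^*(P,A)$ is an isomorphism, with inverse the restriction to $M$. Moreover $V_J=V_{\bar J}$, where $\bar J$ is the image of $J$ in $M$. Therefore $r_J(\supp_J\sigma)=r_{\bar J}(\supp_{\bar J}\sigma)$ in $V_G$, and the union of these sets is $r_M(\supp\sigma)$. The last assertion follows from Theorem~\ref{thm:strat}.
\end{proof}

\section{Proof of Theorem~\ref{thm:spectrum}}\label{sec:proof}

Every finite subgroup of $G$ is conjugate into one of finitely many vertex stabilizers, and each of these has an open normal pro-$p$ subgroup. So there is an integer $N$, prime to $p$, that is divisible by the order of every finite subgroup of order prime to $p$. For a compact subgroup $K$ and a prime $\ell\neq p$, a Sylow $\ell$-subgroup of $K$ is finite and maps isomorphically onto one of $K/K_0$. In particular, $N$ kills $\rH^{>0}(K,A)$.

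\begin{lemma}\label{lem:chern}
For each prime $\ell\mid N$ and each $1\leq i\leq N$, there are classes $c_{i,\ell}(K)\in\rH^{2i}(K,A)$, defined for all compact $K\subset G$, which are killed by a power of $\ell$ and are compatible with restriction and conjugation. The module $\rH^*(K,A)$ is finite over the $A$-algebra they generate.
\end{lemma}

\begin{proof}
For a group $Q$ of order dividing $N$, let $\rho_Q$ be the sum of $N/|Q|$ copies of the complex regular representation. The pullback of $\rho_Q$ along any injection $Q'\to Q$ is isomorphic to $\rho_{Q'}$. So if $Q$ is a Sylow $\ell$-subgroup of $K/K_0$, the Chern class $c_i(\rho_Q)\in\rH^{2i}(Q,\ZZ)$ is a stable element. It is therefore the restriction of a unique $\ell$-primary class on $K/K_0$. Let $c_{i,\ell}(K)$ be the image of this class in $\rH^{2i}(K,A)$. It is the only $\ell$-primary class that restricts to $c_i(\rho_{Q'})$ on every $\ell$-subgroup $Q'\subset K$, which gives the compatibilities.

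The representation $\rho_Q$ is faithful. By Venkov's argument with the fibration $U(N)/Q\to BQ\to BU(N)$, the module $\rH^*(Q,A)$ is finite over the $A$-algebra generated by the Chern classes of $\rho_Q$. Now $\rH^{>0}(K,A)$ embeds in the sum of the cohomologies of the Sylow $\ell$-subgroups for $\ell\mid N$, and the lemma follows.
\end{proof}

The resolution \eqref{eq:chains} gives the isotropy spectral sequence
\begin{equation}\label{eq:ss}
E_1^{ij}=\prod_{\sigma\in\Sigma_i}\rH^j(H_\sigma,A)\Longrightarrow\rH^{i+j}(H,A),\qquad 0\leq i\leq d.
\end{equation}
Since $H$ preserves the ordering of the vertices of each simplex, the Alexander--Whitney diagonal is equivariant. So, as for discrete groups \cite{Bro}, the spectral sequence is multiplicative, and it is graded commutative from the second page on.

Put $B_i=\prod_{\sigma\in\Sigma_i}\rH^{\ev}(H_\sigma,A)$. The two ends of an edge define two ring homomorphisms $B_0\rightrightarrows B_1$. Their equalizer is $R:=E_2^{0,\ev}$.

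\begin{lemma}\label{lem:edge}
The edge map $\epsilon:\rH^{\ev}(H,A)\to R$ has nilpotent kernel. If $x\in R$ is homogeneous of positive degree and killed by a power of a prime $\ell$, then $x^{\ell^m}$ lies in the image of $\epsilon$ for some $m$. The map $\epsilon$ induces a bijection on prime spectra.
\end{lemma}

\begin{proof}
The kernel lies in the first step of a multiplicative filtration of length $d$, so it is nilpotent.

Let $\ell^ax=0$ with $a\geq1$. If $x$ survives to the page $E_s$, then
$$d_s(x^{\ell^a})=\ell^ax^{\ell^a-1}d_s(x)=0.$$
Only finitely many differentials are nonzero, so some $x^{\ell^m}$ is a permanent cycle.

Such elements $x$, for the various $\ell\mid N$, generate $R$ over $A$. So $R$ is integral over the image of $\epsilon$, and the map on spectra is surjective. A homomorphism from $R$ to a field kills $x$ if the characteristic is not $\ell$. If the characteristic is $\ell$, its value on $x$ is determined by its value on $x^{\ell^m}$. So the homomorphism is determined by its composite with $\epsilon$, and the map on spectra is injective.
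\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
(i) The classes $c_{i,\ell}$ define elements of $R$. By Lemma~\ref{lem:edge}, we can lift a power of each of them to $\rH^{\ev}(H,A)$. Let $S$ be the finitely generated $A$-algebra generated by these lifts. Every compact $K\subset H$ is conjugate into a vertex stabilizer, so the lifts restrict on $K$ to powers of the $c_{i,\ell}(K)$. By Lemma~\ref{lem:chern}, $\rH^*(K,A)$ is finite over $S$.

For $H'\subset H$ of finite type, the spectral sequence \eqref{eq:ss} for $H'$ is a spectral sequence of $S$-modules, and its first page is finite over $S$. As $S$ is Noetherian, $\rH^*(H',A)$ is finite over $S$. This applies in particular to $H'=H$.

(ii) By Lemma~\ref{lem:edge}, we may replace $\rH^{\ev}(H,A)$ by $R$. By (i), the ring $R$ is Noetherian, and $B_0$ and $B_1$ are finite over it. Since $R\subset B_0$, every prime $\fp$ of $R$ lies under a prime of $B_0$. This proves surjectivity.

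Every pair $(K,\fq)$ is equivalent to one given by a prime of $B_0$. Form the finite graph whose vertices are the primes of $B_0$ over $\fp$ and whose edges are the primes of $B_1$ over $\fp$. The two ends of an edge are equivalent, so for injectivity it suffices to show that this graph is connected.

Let $\widehat R$ be the completion of $R_\fp$. By flatness, $\widehat R$ is the equalizer of
$$B_0\otimes_R\widehat R\rightrightarrows B_1\otimes_R\widehat R .$$
These two rings are products of complete local rings, indexed by the vertices and by the edges. A connected component of the graph therefore defines a nonzero idempotent in the equalizer. As $\widehat R$ is local, that idempotent is $1$, and the graph is connected.

Finally, let $\fq\in\Spec\rH^{\ev}(K,A)$ lie over a homogeneous prime. The homogeneous elements of $\fq$ generate a prime $\fq^*\subset\fq$ lying over the same prime. Primes in a fiber of a finite map are incomparable, so $\fq=\fq^*$.
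\end{proof}

\section{The Jordan decomposition}\label{sec:jordan}

From now on, $A=k$ is a field of characteristic $\ell>0$, with $\ell\neq p$.

\subsection{Sources}
A \emph{source} in a group $H$ is a pair $(E,\fq)$, where $E\subset H$ is an elementary abelian $\ell$-subgroup and $\fq$ is a prime of $\rH^{\ev}(E,k)$ that comes from no proper subgroup of $E$.

\begin{lemma}\label{lem:source}
Let $H$ be a finite group or a subgroup of $G$ of finite type. Every prime of $\rH^{\ev}(H,k)$ is the image of a source, and this source is unique up to $H$-conjugacy.
\end{lemma}

\begin{proof}
For finite groups this is Quillen's stratification theorem \cite{Qui}. For a compact group $K$, the Schur--Zassenhaus theorem says that each $\ell$-subgroup of $K/K_0$ lifts to $K$, uniquely up to $K_0$-conjugacy. So the lemma holds for $K$. An inclusion of compact groups takes a source of a prime to a source of its image. The general case now follows from Theorem~\ref{thm:spectrum}(ii).
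\end{proof}

Fix $\fp\in V_G$ and a source $(E,\fq)$ of $\fp$, and let $D$ be its stabilizer in $G$.

The group $D$ is of finite type. Indeed, it stabilizes the nonempty convex subcomplex $\cB^E$. For a simplex $\sigma$, the orbits of the centralizer of $E$ on the $E$-fixed translates of $\sigma$ inject into the set of $G_\sigma$-conjugacy classes of homomorphisms $E\to G_\sigma$. That set is finite by Schur--Zassenhaus.

By Theorem~\ref{thm:spectrum}(i), the fiber of $V_D\to V_G$ over $\fp$ is a finite set of pairwise incomparable primes. It contains the image $\fp'$ of $\fq$. So we can choose a homogeneous $\zeta\in\rH^{\ev}(D,k)$ that lies in every prime of this fiber except $\fp'$, and does not lie in $\fp'$. By Proposition~\ref{prop:support}(ii), the formula
$$\Phi(X)=\res_DX\otimes k[\zeta^{-1}]$$
defines a functor $\Phi:\cT(G)_\fp\to\cT(D)_{\fp'}$. It is exact and preserves direct sums. It preserves tensor products because $k[\zeta^{-1}]$ is idempotent. We will show that it is an equivalence.

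For a compact subgroup $K\supseteq E$, write $\fp_K\in V_K$ for the image of $\fq$. The only source of $\fp'$ in $D$ is $(E,\fq)$. Hence, for a compact subgroup $J\subset D$,
\begin{equation}\label{eq:fiber}
\text{the fiber of $V_J\to V_D$ over $\fp'$ is $\{\fp_J\}$ if $E\subset J$, and is empty otherwise.}
\end{equation}

\subsection{Comparing invariants}
Let $K\supseteq E$ be a compact open subgroup of $G$, and let $K'\subset K$ be an open normal pro-$p$ subgroup. Put
$$J=K\cap D,\qquad J'=K'\cap D,\qquad \bar K=K/K',\qquad \bar J=J/J'.$$
Since $K'\cap E=1$, an element of $K'$ that normalizes $E$ centralizes it. So $J'$ is the centralizer of $E$ in $K'$. By Schur--Zassenhaus, $\bar J$ is the whole stabilizer of $(E,\fq)$ in $\bar K$.

The subgroup $D$ is usually not open, so $X^{J'}$ can be much larger than $X^{K'}$. The next lemma says that the difference is invisible at $\fp_J$.

\begin{lemma}\label{lem:brauer}
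Let $X$ be a complex of smooth $k[K]$-modules. There is a decomposition $X^{J'}=X^{K'}\oplus X'$ of complexes of $k[J]$-modules with $\fp_J\notin\supp_JX'$.
\end{lemma}

\begin{proof}
Let $e_{J'}$ and $e_{K'}$ be the averaging operators. Put $f=e_{J'}-e_{K'}$ and $X'=fX$. The operator $f$ is an idempotent commuting with $J$. Decompose $X$ as in \eqref{eq:levels}, with $K_0=K'$. By (S3), it suffices to show that $\fq\notin\supp_E(fX_n)$ for each $n$.

Let $Q=K'/K_n$, a finite $p$-group on which $E$ acts by conjugation. The action is coprime, so $J'$ maps onto the fixed subgroup $Q^E$. Thus $f$ acts on $X_n$ as the element
$$\frac1{|Q^E|}\sum_{g\in Q^E}g-\frac1{|Q|}\sum_{g\in Q}g$$
of $k[Q]$. We have $|Q|\equiv|Q^E|$ modulo $\ell$, so the coefficient of each $g\in Q^E$ is zero. Hence this element is a linear combination of sums over $E$-orbits whose stabilizers $E'$ are proper subgroups of $E$.

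Multiplying by $f$ on both sides, we see that the identity of $fX_n$ is a sum of relative traces, from such subgroups $E'$, of $E'$-equivariant endomorphisms of $fX_n$. So $fX_n$ is a summand of a finite sum of complexes $\ind_{E'}^E\res_{E'}(fX_n)$. By Lemma~\ref{lem:compact}, its support lies in the union of the images of the $V_{E'}$. This union does not contain $\fq$.
\end{proof}

\subsection{Generators}
For $K,K'$ as above and $Y\in\cT(\bar J)$ with support in $\{\fp_J\}$, put
$$P_Y=\ind_K^G\big(\ind_{\bar J}^{\bar K}Y\big)\in\cT(G)_\fp .$$

\begin{lemma}\label{lem:generators}
As $K$, $K'$ and $Y$ vary, the objects $P_Y$ generate $\cT(G)_\fp$ as a localizing subcategory, and the objects $\ind_J^DY$ generate $\cT(D)_{\fp'}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:building} and \eqref{eq:levels}, the category $\cT(G)_\fp$ is generated by objects $\ind_K^GU$, where $K$ is compact open and $U\in\cT(K/K')$ is supported over $\fp$. By (S2), we may assume that the support of $U$ is a single point. By Lemma~\ref{lem:source}, after conjugating we may assume that $E\subset K$ and that this point is $\fp_K$.

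The objects $\ind_{\bar J}^{\bar K}Y$ generate a localizing subcategory of $\cT(\bar K)$. It is an ideal by \eqref{eq:projection}, and its support is $\{\fp_K\}$. So it contains $U$, which proves the first assertion.

For the second, apply Lemma~\ref{lem:building} to $D$ acting on $\cB^E$. The stabilizers have the form $J=K\cap D$ with $K\supseteq E$, and the groups $J'$ form a basis of neighborhoods of the identity in $J$. Now use \eqref{eq:levels} and \eqref{eq:fiber}.
\end{proof}

\begin{lemma}\label{lem:mackey}
The natural map $u:\ind_J^DY\to\res_DP_Y\to\Phi(P_Y)$ is an isomorphism.
\end{lemma}

\begin{proof}
Put $U=\ind_{\bar J}^{\bar K}Y$, which has support in $\{\fp_K\}$. The Mackey formula gives
$$\res_DP_Y=\bigoplus_{g\in D\backslash G/K}\ind_{D\cap gKg^{-1}}^D({}^gU).$$
Suppose that $\fp'$ lies in the support of the summand indexed by $g$. By \eqref{eq:fiber}, the pair $g^{-1}\cdot(E,\fq)$ is then a source of $\fp_K$ in $K$. By Lemma~\ref{lem:source}, it is $K$-conjugate to $(E,\fq)$. So $g\in DK$.

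For the summand indexed by $g=1$, use the Mackey formula again:
$$\res_{\bar J}U=\bigoplus_{h\in\bar J\backslash\bar K/\bar J}\ind_{\bar J\cap h\bar Jh^{-1}}^{\bar J}({}^hY).$$
Suppose that $\fp_J$ lies in the support of the summand indexed by $h$. Then some point of $V_{\bar J\cap h\bar Jh^{-1}}$ maps both to $\fp_J$ and to $h\cdot\fp_J$. Any source of this point equals both $(E,\fq)$ and $h\cdot(E,\fq)$. So $h\in\bar J$.

We have shown that $\res_DP_Y=\ind_J^DY\oplus U'$, where the support of $U'$ lies over $\fp$ and avoids $\fp'$. So $\supp U'\subset V(\zeta)$, whereas the support of $\ind_J^DY$ is disjoint from $V(\zeta)$. An object with empty support is zero by Theorem~\ref{thm:strat}. By (S1) and (S5), tensoring with $k[\zeta^{-1}]$ therefore kills $U'$ and leaves $\ind_J^DY$ unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:jordan}]
Let $X\in\cT(G)_\fp$. Consider the maps
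\begin{align*}
\Hom_G(P_Y,X)=\Hom_{\bar J}(Y,X^{K'})&\longrightarrow\Hom_{\bar J}(Y,X^{J'})=\Hom_J(Y,X)\\
&\longrightarrow\Hom_J(Y,\Phi X)=\Hom_D(\ind_J^DY,\Phi X),
\end{align*}
where the equalities are adjunctions. The cones of $X^{K'}\to X^{J'}$ and of $\res_JX\to\res_J\Phi X$ are supported in the fiber of $V_J\to V_G$ over $\fp$. Their supports avoid $\fp_J$, by Lemma~\ref{lem:brauer} and by (S5) respectively. The primes in this fiber are pairwise incomparable, so (S4) shows that both arrows are bijective.

By naturality, the composite sends a morphism $a$ to $\Phi(a)\circ u$. By Lemma~\ref{lem:mackey}, the map
$$\Hom_G(P,X)\to\Hom_D(\Phi P,\Phi X)$$
is therefore bijective for $P=P_Y$ and all $X\in\cT(G)_\fp$. The objects $P$ with this property form a localizing subcategory, so $\Phi$ is fully faithful by Lemma~\ref{lem:generators}.

The essential image of $\Phi$ is then a localizing subcategory. It contains the generators $\ind_J^DY$ of $\cT(D)_{\fp'}$, so $\Phi$ is an equivalence.
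\end{proof}

\begin{rem}
Suppose that $k$ is algebraically closed and that $\fp$ is a closed point of $\operatorname{Proj}\rH^*(G,k)$. Then $\fq$ is a line in $E\otimes k$ that lies in no proper subspace defined over $\mathbb F_\ell$. The quotient of $D$ by the centralizer of $E$ acts faithfully on this line, so it is cyclic of order prime to $\ell$.
\end{rem}

\section{Parametrizing the spectrum: the dual group}\label{sec:dual}

In this section $k=\overline{\mathbb F}_\ell$, and $\ell$ is not a torsion prime for $\bG$. By Steinberg \cite[Thm.~2.28]{Ste}, every elementary abelian $\ell$-subgroup of $\bG(\overline F)$ then lies in a torus and has connected reductive centralizer.

\subsection{The groups $\bG_\xi$}
Let $\xi\in\ft$ have $\Gamma$-stable $W$-orbit. Write $\xi=\sum_it_i\otimes\lambda_i$, with $t_i\in\bT(F^s)[\ell]$ and with the $\lambda_i\in k$ linearly independent over $\mathbb F_\ell$. The $t_i$ generate the smallest subgroup $E_\xi$ such that $\xi\in E_\xi\otimes k$. An element of $W\rtimes\Gamma$ fixes $\xi$ if and only if it fixes $E_\xi$ pointwise.

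Let $R_\xi$ be the set of roots that vanish on $\xi$, or equivalently are trivial on $E_\xi$. Since the centralizer of $E_\xi$ is connected, the stabilizer of $\xi$ in $W$ is the Weyl group of $R_\xi$. Fix a positive system in $R_\xi$. For each $\gamma\in\Gamma$, there is a unique $w_\gamma\in W$ such that $w_\gamma\gamma$ fixes $\xi$ and preserves this positive system. By uniqueness, $\gamma\mapsto w_\gamma\gamma$ is an action of $\Gamma$ on the based root datum with torus $\bT$ and roots $R_\xi$. We let $\bG_\xi$ be the quasisplit group it defines. There is a $\Gamma$-equivariant inclusion $Z(\widehat G)\subset Z(\widehat G_\xi)$.

\subsection{The parametrization}

\begin{proof}[Proof of Theorem~\ref{introthm:dual}]
For $E$ elementary abelian, the Bocksteins of the classes of degree one identify the $k$-points of $\rH^{\ev}(E,k)$ with $E\otimes k$, naturally in $E$. By Lemma~\ref{lem:source}, $V_G(k)$ is thus the set of $G$-conjugacy classes of pairs $(E,v)$, where $v\in E\otimes k$ lies in $E'\otimes k$ for no proper subgroup $E'\subset E$.

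\emph{The map.} Given $(E,v)$, let $\bM$ be the centralizer of $E$, and let $\bS$ be a maximal $F$-torus of $\bM$. Then $\bS$ is a maximal torus of $\bG$, and it contains the central subgroup $E$ of $\bM$. A Borel subgroup of $\bG$ over $F^s$ containing $\bS$ identifies $\bS$ with $\bT$, and sends $v$ to some $\xi\in\ft$. The maximal tori of $\bM$ are conjugate over $F^s$, so the $W$-orbit of $\xi$ is independent of the choices.

The Galois actions on $\bS$ and $\bT$ differ by elements of $W$, and $\Gamma$ fixes $v$. So the orbit of $\xi$ lies in $\fc^\Gamma$. The group $\bM$ has roots $R_\xi$, and the Galois action on its based root datum fixes $\xi$. That action is therefore $\gamma\mapsto w_\gamma\gamma$, and $\bM$ is an inner form of $\bG_\xi$.

\emph{Surjectivity.} Let $\xi$ represent a point of $\fc^\Gamma$, and let $\bS$ be the twist of $\bT$ by the cocycle $(w_\gamma)$. Then $E_\xi\subset\bS(F)$. If $\bG$ is quasisplit, the natural $\Gamma$-stable conjugacy class of embeddings $\bS\to\bG$ contains one defined over $F$ \cite[Lem.~3.2.2]{Kal}. The image of $(E_\xi,\xi)$ is then a point over $\xi$.

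\emph{The fibers.} Fix $(E,v)$ over $\xi$, with centralizer $\bM$. The pairs over $\xi$ are its conjugates by those $g\in\bG(F^s)$ for which $gEg^{-1}\subset G$. This condition says that $g^{-1}\gamma(g)\in\bM(F^s)$ for all $\gamma\in\Gamma$. An automorphism of $E$ fixing $v$ is trivial, so the stabilizer of $(E,v)$ in $\bG(F^s)$ is $\bM(F^s)$. The fiber is therefore
$$G\backslash(\bG/\bM)(F)=\ker\big(H^1(F,\bM)\to H^1(F,\bG)\big).$$
By Kottwitz's theorem \cite{Kot}, which holds in all characteristics \cite[\S11.7]{KP}, $H^1(F,\bM)$ is functorially the torsion subgroup of $\pi_1(\bM)_\Gamma=X^*(Z(\widehat G_\xi)^\Gamma)$. The same holds for $\bG$. So the kernel is the torsion subgroup of $X^*\big(Z(\widehat G_\xi)^\Gamma/Z(\widehat G)^\Gamma\big)$, as required.
\end{proof}

\begin{rem}
Let $e$ be the order of $q$ modulo $\ell$. For $GL_n(F)$, Frobenius scales the $i$th elementary symmetric function on $\ft$ by $q^{\pm i}$. So $\fc^\Gamma$ is an affine space of dimension $\lfloor n/e\rfloor$. The centralizers $\bM$ are products of general linear groups over extensions of $F$, so $V_G(k)\to\fc^\Gamma$ is bijective.

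For $SL_2(F)$ with $e=2$, the set $\fc^\Gamma$ is a line. For $\xi\neq0$, the group $\bG_\xi$ is the unramified elliptic torus, and the component group has order two. So $V_G(k)$ consists of two lines meeting at the origin, one for each conjugacy class of maximal compact subgroups.
\end{rem}

\end{document}
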